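# Simple graded Lie superalgebras of linear growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the graded-simple ℤ-graded Lie superalgebras of linear growth. No Virasoro subalgebra, locality or finite generation is assumed. This is the super analogue of Mathieu's 1986 theorem for Lie algebras. It shows that the Virasoro axiom in the definition of a superconformal algebra follows from the other axioms once the grading is unbounded in both directions. The classification contains one series that is absent from the Kac–van de Leur list. The main tool is a general theorem: a graded-simple module of linear growth, unbounded in both directions, over any finitely generated graded Lie superalgebra is realized by differential operators on the circle.

## 1. Introduction

The ground field is ℂ. *Graded* means ℤ-graded, compatibly with parity, with finite-dimensional components. Ideals and submodules respect parity.

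A graded space $M$ has *linear growth* if $\sum_{|i|\le n}\dim M_i=O(n)$. It is *two-sided* if its support is unbounded above and below. A graded Lie superalgebra $L$ is *graded-simple* if $[L,L]\neq0$ and its only graded ideals are $0$ and $L$. We write $L^\pm=\bigoplus_{\pm n>0}L_n$.

### Previous results

Mathieu classified the graded-simple Lie algebras of growth at most one [M1], and later those of polynomial growth [M2].

For superalgebras, Kac and van de Leur [KL] added the hypothesis that $L$ contains the centerless Virasoro algebra $\mathrm{Vir}$. They conjectured a list of the resulting *superconformal algebras*, later enlarged by the algebra $CK(6)$ of [ChK]. The main advances since then are the following.

- Fattori and Kac classified the finite simple Lie conformal superalgebras [FK].
- Twisted forms of the smallest ones were determined in [SS], [KLP] and [CP].
- Kac, Martínez and Zelmanov treated graded-simple Jordan superalgebras with bounded dimensions [KMZ].
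- Billig proved that superconformal algebras are spanned by local fields [B].
- Chen, Liu and Yang [CLY] recently proved the Kac–van de Leur conjecture. They assume that $L$ is simple and contains $\mathrm{Vir}$, and that the degree-zero Virasoro generator acts diagonally, with bounded multiplicities and with spectrum in finitely many cosets of ℤ.

The proofs in [B] and [CLY] rest on the representation theory of the given Virasoro subalgebra. We solve the ℤ-graded classification problem without that subalgebra, and we do not use their results.

### New results

Let $\mathcal O_N=\mathbb C[z^{\pm1},\eta_1,\dots,\eta_N]$, with $\eta_i$ odd. Put $D=z\partial_z$ and
$$\operatorname{div}\Big(fD+\sum f_i\partial_{\eta_i}\Big)=Df+\sum(-1)^{|f_i|}\partial_{\eta_i}f_i .$$
A prime on a Lie superalgebra denotes its derived algebra. Define:

- $W(N)=\operatorname{Der}\mathcal O_N$, for $N\ge0$.
- $S(N;\gamma)=\{X:\operatorname{div}(z^\gamma X)=0\}'$, for $N\ge2$ and $\gamma\in\mathbb C$.
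- $\widetilde S(N)=\{X:\operatorname{div}((1+\eta_1\cdots\eta_N)X)=0\}'$, for even $N\ge2$.
- $K(N;1)$ and $K(N;2)$, for $N\ge1$: the derived algebras of the contact fields for $dz+\sum\eta_id\eta_i$ and for $dz+z\eta_1d\eta_1+\sum_{i>1}\eta_id\eta_i$.
- $CK(6)\subset K(6;1)$: the Cheng–Kac algebra, realized as in §6.2.

A grading on such an algebra, or on an algebra of polynomial vector fields in $z,\eta$, is *diagonal* if it comes from a grading of the coordinate ring in which $z$ is homogeneous of nonzero degree and $\sum\mathbb C\eta_i$ is a graded subspace.

**Theorem A.** *Every graded-simple Lie superalgebra of linear growth is isomorphic, as a graded algebra, to one of the following.*

1. *A finite-dimensional simple Lie superalgebra.*
2. *A loop algebra $\bigoplus_n\mathfrak s_{n\bmod P}\,z^n$, where $\mathfrak s$ is a finite-dimensional simple Lie superalgebra with a $\mathbb Z/P$-grading.*
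3. *One of the simple algebras of polynomial vector fields $W(1,N)$, $S(1,N)'$, $K(1,N)$, $E(1,6)$, with a diagonal grading.*
4. *One of $W(N)$, $S(N;\gamma)$, $\widetilde S(N)$, $K(N;1)$, $K(N;2)$, $CK(6)$, with a diagonal grading.*

Loop algebras are not simple, and algebras of types 1 and 3 are not two-sided. This gives:

**Corollary.** *A simple two-sided graded Lie superalgebra of linear growth is of type 4. In particular, it contains a graded copy of $\mathrm{Vir}$.*

Apart from $\widetilde S(N)$, the algebras of type 4 are the known superconformal algebras. The series $\widetilde S(N)$ comes from the conformal algebra $\widetilde S_N$ of [FK], and it cannot be omitted.

**Theorem B.** *The algebra $\widetilde S(N)$ is simple, has bounded dimensions and contains a graded copy of $\mathrm{Vir}$. It is not isomorphic, even as an ungraded Lie superalgebra, to a member of any other family of type 4.*

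So the conjecture as formulated in [MMZ, §1], where the Virasoro generator need not act diagonally, requires this additional series. The version proved in [CLY] is unaffected.

The key to Theorem A is the following result, in which $F$ need not be simple and has no growth restriction.

**Theorem C.** *Let $F$ be a finitely generated graded Lie superalgebra, and let $M$ be a two-sided graded-simple $F$-module of linear growth. There are an integer $P\ge1$ and a graded $F$-module $\widetilde M$ with these properties.*

(a) *The superspace $\widetilde M_n$ depends only on $n\bmod P$. Each $x\in F_a$ acts by a matrix $\widetilde M_n\to\widetilde M_{n+a}$ that is polynomial in $n$ on each residue class.*

(b) *$M$ is a subquotient of $\widetilde M$, and $\dim M_n=\dim\widetilde M_n$ for all but finitely many $n$.*

(c) *If $F$ is two-sided and acts faithfully on $M$, the degrees of the polynomials in (a) are bounded independently of $x$.*

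To prove it, we show that finitely many consecutive components determine $M$. A recurrence argument gives a limit of translates of $M$ on which translation acts through a field automorphism. Cyclicity of the trace then forces all traces to be polynomial.

This draws on ideas from Kac's local Lie algebras [K1], Zhu's trace recursion [Z] and Mathieu's coherent families [M3]. We do not treat polynomial growth of higher degree.

## 2. Results we quote

We use Burnside's theorem, Tsen's theorem and Kac's list of finite-dimensional simple Lie superalgebras [K2]. We also use the following four results.

**(Q1)** [P] Let $B$ be a finitely generated associative algebra. The algebra of functions on its $r$-dimensional representations generated by traces is finitely generated.

**(Q2)** [K3], [FK, §2.2] Let $S$ be an infinite-dimensional simple linearly compact Lie superalgebra with an algebra filtration by open subspaces whose codimensions grow at most linearly. Then $S$ is one of the algebras $W(1,N)$, $S(1,N)'$, $K(1,N)$, $E(1,6)$ of formal vector fields in $t,\xi_1,\dots,\xi_N$. We regard $W(1,1)$ as $K(1,2)$.

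**(Q3)** [CK1, §1], [CK2, §2 and Table 1] Let $S$ be as in (Q2). Every maximal torus of $\operatorname{Der}S$ is conjugate to the standard one, which consists of diagonal linear fields.

Grade $S$ by $\deg\xi_i=1$, with $\deg t=2$ for $K(1,N)$, $E(1,6)$ and $S(1,2)'$, and with $\deg t=1$ otherwise. Then
$$\operatorname{Aut}S=\operatorname{Aut}_1S\rtimes H.$$
Here $H$ preserves the grading, and $\operatorname{Aut}_1S$ is the prounipotent group acting trivially on the associated graded algebra. The stabilizer $H_0$ of $\partial_t$ in $H$ is:

- $GL_N$ for $W(1,N)$, and for $S(1,N)'$ with $N\ge3$;
- $O_N$ for $K(1,N)$, and $SO_6$ for $E(1,6)$;
- $SO_4=SL_2\cdot SL_2$ for $S(1,2)'$.

These groups act by linear substitutions of the $\xi_i$, except for the second $SL_2$ in the last case. Its Lie algebra is a complement to $S$ in $\operatorname{Der}S$. It contains the semisimple element $\sum\xi_i\partial_{\xi_i}$ and the nilpotent element $\xi_1\xi_2\partial_t$.

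**(Q4)** [FK, Theorem 1.1 and §3.2] The annihilation algebra of a finite Lie conformal superalgebra $R$ is $\mathcal A(R)=R\otimes_{\mathbb C[\partial]}\mathbb C[[t]]$, where $\partial$ acts on $\mathbb C[[t]]$ as $-\partial_t$. Its bracket is
$$[a\otimes f,b\otimes h]=\sum_j a_{(j)}b\otimes f^{(j)}h/j!,$$
and $T=1\otimes\partial_t$ is a surjective derivation.

If $R$ is simple, then either $R=\operatorname{Cur}\mathfrak s$, with $\mathfrak s$ finite-dimensional simple and $\mathcal A(R)=\mathfrak s[[t]]$, or $R$ appears in the following table. In the table $T$ acts as $\operatorname{ad}\partial_t$.

| $R$ | $S=\mathcal A(R)/\text{center}$ |
|---|---|
| $W_N$ | all formal vector fields |
| $S_{N,a}$, $N\ge2$ | derived algebra of the fields preserving $e^{at}\mathrm{vol}$ |
| $\widetilde S_N$, $N\ge2$ even | derived algebra of the fields preserving $(1+\xi_1\cdots\xi_N)\mathrm{vol}$ |
| $K_N$ with $N\neq4$, or $K_4'$ | contact fields for $dt+\sum\xi_id\xi_i$ |
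| $CK_6$ | $E(1,6)$ |

The center of $\mathcal A(R)$ is zero unless $R=K_4'$.

## 3. Windows

Let $F$ be generated by $V=\bigoplus_{|a|\le c}F_a$, where $c\ge1$. Let $U$ be the enveloping algebra $U(F)$ with a parity operator $\varepsilon$ adjoined, so that $\varepsilon^2=1$ and $\varepsilon x=(-1)^{|x|}x\varepsilon$. Give $\varepsilon$ degree zero. Graded $F$-supermodules are then the same as graded $U$-modules. The *order* of an element of $U$ refers to the PBW filtration, with $\varepsilon$ of order zero.

A *window* is a finite interval $\Delta\subset\mathbb Z$ with at least $2c+1$ elements. Let $B_\Delta$ be the algebra of $\Delta\times\Delta$ matrices whose $(a,b)$ entry lies in $U_{a-b}$. For a graded module $M$ and $n\in\mathbb Z$, it acts on $M_{n+\Delta}=\bigoplus_{a\in\Delta}M_{n+a}$.

**Lemma 3.1.** *The following hold over any extension field of ℂ.*

(a) *$B_\Delta$ is finitely generated.*

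(b) *If $M$ is two-sided and graded-simple, then every $M_{n+\Delta}$ is a nonzero simple $B_\Delta$-module.*

(c) *Let $M$ be graded-simple and $\widetilde M$ graded, with $\widetilde M_a\cong M_a\ne0$ as $U_0$-modules. Then $M$ is a subquotient of $\widetilde M$. In particular, a graded-simple module is determined by the $U_0$-character of any one nonzero component.*

*Proof.* (a) Read a word in homogeneous elements of $V$ as a path of degrees from $b$ to $a$, where $a,b\in\Delta$. It suffices to show that the words whose paths stay in $\Delta$ span $U(F)_{a-b}$.

The bracket of a letter of negative degree with a letter of nonnegative degree lies in $V$. So, modulo shorter words and up to sign, these two kinds of letters can be shuffled freely.

Choose $j$ with $[j-c,j+c]\subset\Delta$. At a position $\le j$, use the next nonnegative letter. At a position $>j$, use the next negative letter. Once one kind is exhausted, the path moves monotonically to $a$. This path stays in $\Delta$, and induction on length proves the claim.

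(b) If $M_{n+\Delta}=0$, the components above this window form a nonzero proper submodule. Simplicity follows because $Uv=M$ for each nonzero homogeneous $v$.

(c) The $U_0$-module $M_a$ is simple. Every proper graded submodule of $U\otimes_{U_0}M_a$ therefore vanishes in degree $a$, so there is a unique maximal one. Both $M$ and $U\widetilde M_a$ are nonzero quotients of this induced module. ∎

## 4. Proof of Theorem C

### Step 1. A recurrent limit of translates

Let $\mu$ be an ultralimit of the normalized counting measures on $[-n,n]$. It is a translation-invariant, finitely additive probability measure on ℤ. By linear growth there is a constant $C$ such that
$$\mu\{n:\dim M_n>d\}\le C/d\qquad(d\ge1).$$
Put $\Delta_0=[0,2c]$. For some $r$, the set of $n$ with $\dim M_{n+\Delta_0}=r$ has positive measure.

Let $\mathcal T$ be the trace algebra (Q1) for $r$-dimensional representations of $B_{\Delta_0}$. For an ideal $\mathfrak p\subset\mathcal T$, put
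$$A(\mathfrak p)=\{n:\dim M_{n+\Delta_0}=r\text{ and }\mathfrak p\text{ vanishes at }M_{n+\Delta_0}\}.$$
Since $\mathcal T$ is Noetherian, we can choose $\mathfrak p$ maximal subject to $\mu(A(\mathfrak p))>0$. By translation invariance, there is $P\ge1$ such that $A=A(\mathfrak p)\cap(A(\mathfrak p)-P)$ has positive measure.

Choose numbers $d_i$, for $i\in\mathbb Z$, with $\sum C/d_i<\mu(A)$. The following sets have the finite intersection property: $A$, the complements of all null sets, and the sets $\{n:\dim M_{n+i}\le d_i\}$. Let $\mathcal U$ be an ultrafilter containing them. Form the ultraproducts over $n$:
$$\Omega=\mathbb C^{\mathbb Z}/\mathcal U,\qquad \mathcal M_i=\prod\nolimits_{\mathcal U}M_{n+i},\qquad\mathcal M=\bigoplus_i\mathcal M_i .$$
The field $\Omega$ is algebraically closed, and each $\mathcal M_i$ is finite-dimensional over it.

For a finitely generated algebra, Burnside's criterion for simplicity in a given dimension involves only words of bounded length. By Lemma 3.1, every $\mathcal M_\Delta$ is therefore nonzero and simple. So $\mathcal M$ is graded-simple over $\Omega$.

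For $u\in U_0$, put $\tau_i(u)=\operatorname{tr}(u\mid\mathcal M_i)$. Let $K\subset\Omega$ be the field generated over ℂ by all these traces.

The traces in any one window already generate $K$. Indeed, by Lemma 3.1(c), a ℂ-automorphism of $\Omega$ fixing them preserves the isomorphism class of $\mathcal M$, and so fixes all traces. In particular, $K$ is finitely generated.

By maximality of $\mathfrak p$, a function outside $\mathfrak p$ vanishes only on a null subset of $A(\mathfrak p)$. Thus the evaluation maps $\mathcal T\to\Omega$ at $\mathcal M_{\Delta_0}$ and at $\mathcal M_{P+\Delta_0}$ both have kernel $\mathfrak p$. Both images have fraction field $K$. Hence a ℂ-automorphism $\sigma$ of $K$ carries the first character to the second.

Extend $\sigma$ to $\Omega$. By Lemma 3.1(c), the twist of $\mathcal M$ by $\sigma$ is its translate by $P$. Therefore
$$\sigma(\tau_i(u))=\tau_{i+P}(u)\qquad(i\in\mathbb Z,\ u\in U_0).\tag{1}$$
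We may replace $(\sigma,P)$ by $(\sigma^m,mP)$ at any time.

### Step 2. The traces are polynomial

Put
$$\mathcal P_d=\{f\in\Omega:(\sigma^m-1)^{d+1}f=0\text{ for some }m\ge1\}.$$
This is a $\sigma$-stable ℂ-subspace.

*Claim. If $u\in U(F)_0$ has order at most $d$, then $\tau_i(u)\in\mathcal P_d$ for all $i$.*

We use induction on $d$, the case $d=0$ being clear. Odd elements have trace zero. So we may assume that $u$ is even and is a product of $d$ homogeneous elements of $F$. Modulo lower order, the factors can be permuted up to sign. There are three cases.

*Some factor has degree $n\neq0$.* Write $u=xw$ with $\deg x=n$. Since $\operatorname{tr}(wx\mid\mathcal M_i)=\operatorname{tr}(xw\mid\mathcal M_{i+n})$, we have
$$\tau_i(u)-(-1)^{|x|}\tau_{i+n}(u)=\tau_i([x,w])\in\mathcal P_{d-1}.$$
Iterating $2P$ times and using (1) gives $(\sigma^{2|n|}-1)\tau_i(u)\in\mathcal P_{d-1}$. Hence $\tau_i(u)\in\mathcal P_d$.

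*Some factor $x$ is odd of degree zero.* Then $2\tau_i(xw)=\tau_i([x,w])\in\mathcal P_{d-1}$.

*All factors are even of degree zero.* By polarization, we may assume $u=x^d$. The eigenvalues of $\operatorname{ad}x$ on $F$ are complex, and $\mathcal M$ is graded-simple. So all eigenvalues of $x$ on $\mathcal M$ lie in one coset $\lambda+\mathbb C$. By (1), $\sigma$ permutes these eigenvalues, so $\sigma\lambda-\lambda\in\mathbb C$. Now $\tau_i(x^d)$ is a complex polynomial in $\lambda$ of degree at most $d$, and hence lies in $\mathcal P_d$. The claim is proved.

Let $K^\circ\subset K$ be the field generated by the $\tau_i(u)$ with $u\in U(F)_0$. The remaining generators of $K$ are the supertraces $\tau_i(\varepsilon u)$.

Let $\Pi\mathcal M$ be $\mathcal M$ with the sign of $\varepsilon$ reversed. The ordinary traces determine the characters of $\mathcal M\oplus\Pi\mathcal M$. An automorphism of $\Omega$ over $K^\circ$ therefore sends $\mathcal M$ to $\mathcal M$ or to $\Pi\mathcal M$, and so multiplies all supertraces by the same sign. Consequently, *the product of any two supertraces lies in $K^\circ$.*

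The field $K^\circ$ is finitely generated, being a subfield of $K$. After passing to a power of $\sigma$, the claim shows that it is generated by elements killed by powers of $\sigma-1$. Let $k_0\subset K^\circ$ be the fixed field of $\sigma$.

If $K^\circ=k_0$, then $\sigma^2$ fixes all traces, so $\mathcal M$ is isomorphic to its translate by $2P$. We call this the *periodic case*. In this case double $P$ and go directly to Step 4.

Otherwise there is $f\in K^\circ$ with $(\sigma-1)^2f=0\ne(\sigma-1)f$. Then $\nu=f/(\sigma f-f)$ satisfies $\sigma\nu=\nu+1$, and is therefore transcendental over $k_0$. By induction, every element of $K^\circ$ killed by a power of $\sigma-1$ lies in $k_0[\nu]$. Thus $K^\circ=k_0(\nu)$.

A rational function of $\nu$ that lies in $\mathcal P_d$ is a polynomial of degree at most $d$. By the claim, this applies to ordinary traces of elements of order at most $d$.

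Now let $s=\tau_i(\varepsilon u)\neq0$, with $u\in U(F)_0$ even of order at most $d$. This is a signed sum of eigenvalues of $u$. By Newton's identities, these eigenvalues are integral over $k_0[\nu]$, and their products with $\nu^{-d}$ are integral over $k_0[\nu^{-1}]$. Hence $s^2=f(\nu)$ for a polynomial $f$ of degree at most $2d$.

Moreover, $f(\nu)f(\nu+1)=(s\,\sigma s)^2$ is a square in $k_0(\nu)$. So the roots of $f$ of odd multiplicity form a finite set invariant under translation by $1$, which must be empty. Thus $s=\sqrt\alpha\,q(\nu)$, with $\alpha\in k_0$ and $q\in k_0[\nu]$. Note that $\sigma^2$ fixes $\sqrt\alpha$.

Double $P$, halve $\nu$, and let $k$ be the algebraic closure of $k_0$ in $\Omega$. We have shown that for each $i$, and each $u\in U_0$ of order at most $d$, there is a polynomial $p$ over $k$ with
$$\deg p\le d,\qquad\tau_{i+Pj}(u)=p(\nu+j)\quad(j\in\mathbb Z).\tag{2}$$
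From now on, $\sigma$ denotes the $k$-automorphism $\nu\mapsto\nu+1$ of $k(\nu)$.

### Step 3. The matrices are polynomial

*A form over $k(\nu)$.* Fix $a$ with $\mathcal M_a\neq0$. The image of $U_0$ contains a basis of $\operatorname{End}\mathcal M_a$. By (2) and nondegeneracy of the trace form, the $k(\nu)$-span of this image is a $k(\nu)$-form of $\operatorname{End}\mathcal M_a$. It is split, by Tsen's theorem. So there is $v\in\mathcal M_a$ such that $k(\nu)U_0v$ is a $k(\nu)$-form of $\mathcal M_a$.

Put $\mathcal V=k(\nu)Uv$. By simplicity, for each $n$ finitely many elements of $U_{a-n}$ define an injection $\mathcal M_n\to\mathcal M_a^{\oplus l}$. It carries $\mathcal V_n$ into $\mathcal V_a^{\oplus l}$. Hence $\mathcal V$ is a $k(\nu)$-form of $\mathcal M$.

By (2) and Lemma 3.1(c), there is a $\sigma$-semilinear bijection $\theta:\mathcal V\to\mathcal V$ of degree $P$ that commutes with $U$.

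*An invariant lattice.* A *lattice* will mean a graded $U$-stable $k[\nu]$-submodule of $\mathcal V$ whose components are finitely generated and span those of $\mathcal V$. We use the same term over the local rings $O_b=k[\nu]_{(\nu-b)}$, for $b\in k$.

The module $\Lambda=k[\nu]Uv$ is a lattice. Indeed, by (2) the image of $k[\nu]U_0$ in $\operatorname{End}\mathcal V_a$ lies in the $k[\nu]$-span of the trace-dual of a basis chosen from $U_0$. So $\Lambda_a$ is finitely generated. Each $\Lambda_n$ embeds in some $\Lambda_a^{\oplus l}$.

We now modify $\Lambda$ so that $\theta$ preserves it up to a scalar. The map $\theta$ carries $O_b$-lattices to $O_{b-1}$-lattices. For $b$ in a set of representatives of $k/\mathbb Z$, and $j\in\mathbb Z$, put
$$\Lambda^{(b-j)}=\theta^j(O_b\Lambda).$$
Then $\theta\Lambda^{(b)}=\Lambda^{(b-1)}$ for every $b\in k$.

Fix a window $\Delta$. For all but finitely many $b$, the image of $O_b\otimes B_\Delta$ is the whole of $\operatorname{End}_{O_b}(O_b\Lambda_\Delta)$. For such $b$, the module $\Lambda^{(b)}_\Delta$ is a scalar multiple of $O_b\Lambda_\Delta$.

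Rescale each $\Lambda^{(b)}$ so that it agrees with $O_b\Lambda$ on $\Delta_0$ for all but finitely many $b$. By the preceding paragraph, the same then holds on each larger window. Therefore $\widehat\Lambda=\bigcap_b\Lambda^{(b)}$ is a lattice whose localizations are the $\Lambda^{(b)}$.

At every $b$, the lattices $\theta\widehat\Lambda$ and $\widehat\Lambda$ differ by a scalar. Comparison in degree $a$ shows that this scalar is a unit for all but finitely many $b$. Thus $\theta\widehat\Lambda=f\widehat\Lambda$ for some $f\in k(\nu)^\times$. Replace $\theta$ by $f^{-1}\theta$.

Choose parity-homogeneous bases of $\widehat\Lambda_0,\dots,\widehat\Lambda_{P-1}$ and transport them by powers of $\theta$. If $x\in F$ is homogeneous, its matrix on $\mathcal M_{i+Pj}$ now has the form
$$X_i(\nu+j),\qquad\text{with }X_i\text{ a polynomial matrix}.\tag{3}$$

### Step 4. Specialization

In both cases, $\mathcal M$ has bases in which the matrices on $\mathcal M_{i+Pj}$ are polynomial in $j$. In the periodic case they are constant. Enlarge $P$ so that $\Delta=[0,P-1]$ is a window.

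Since $F$ is finitely generated, all coefficients of these polynomials lie in a finitely generated ℂ-subalgebra $\Omega_0\subset\Omega$. Represent its generators by complex sequences. As $\Omega_0$ is finitely presented, evaluation at $n$ defines a homomorphism $\Omega_0\to\mathbb C$ for $\mathcal U$-almost all $n$. As $B_\Delta$ is finitely generated, this homomorphism specializes $\mathcal M_\Delta$ to $M_{n+\Delta}$ for $\mathcal U$-almost all $n$.

Fix such an $n$, and let $\widetilde M_{n+i}$ be the specialization of $\mathcal M_i$. This defines a module satisfying (a). By Lemma 3.1(c), $M$ is a subquotient of it.

By Burnside's theorem, simplicity of $\widetilde M_{n+Pj+\Delta}$ at $j=0$ is witnessed by a nonzero determinant, which is polynomial in $j$. So this module is simple for all but finitely many $j$. For those $j$, it equals its nonzero subquotient $M_{n+Pj+\Delta}$. This proves (b).

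### Step 5. The degrees are bounded

Assume the hypotheses of (c). The periodic case is clear, so we bound the degrees in (3). By Step 4, $F$ acts faithfully on $\mathcal V$.

For $|a-b|\le P+c$, each matrix unit $\mathcal V_a\to\mathcal V_b$ is a $k(\nu)$-combination of elements of $U_{b-a}$. Up to translation by $\theta$, there are only finitely many such units. So there is a constant $e$ that bounds both the orders of the elements used and the degrees at infinity of their coefficients.

Let $p$ be an entry of the matrix of $x\in F_n$ on $\mathcal V_a$. Since $F$ is two-sided and generated by $V$, consecutive degrees in its support differ by at most $2c$. So there is $0\ne y\in F_{\delta-n}$ with $|\delta|\le c$. Its matrix on some $\mathcal V_b$ has a nonzero entry $q$. By (3), we may take $0\le b-(a+n)<P$.

For suitable matrix units $E_1:\mathcal V_{a+n}\to\mathcal V_b$ and $E_2:\mathcal V_{b+\delta-n}\to\mathcal V_a$, we have
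$$pq=\operatorname{tr}(E_2\,y\,E_1\,x\mid\mathcal V_a).$$
By (2), the right side has degree at most $2e+(2e+2)$. Since $q$ is a nonzero polynomial, $\deg p\le4e+2$. This proves Theorem C. ∎

## 5. The conformal algebra

Let $R=\bigoplus_{i\in\mathbb Z/P}R_i$ be a $\mathbb Z/P$-graded Lie conformal superalgebra, free of finite rank over $\mathbb C[\partial]$. Its twisted loop algebra is
$$\mathcal L(R)=\bigoplus_{n\in\mathbb Z}R_{\bar n}/(\partial+n)R_{\bar n},\qquad[a_m,b_n]=\big([a_\lambda b]|_{\lambda=m}\big)_{m+n}.$$

In a homogeneous basis of $R$, the structure constants of $\mathcal L(R)$ are polynomial in $(m,n)$ on each pair of residue classes. Conversely, any such polynomial Lie bracket $\beta(m,n)$ arises in this way: put $[a_\lambda b]=\beta(\lambda,-\lambda-\partial)(a,b)$ on basis elements.

We need two elementary facts.

**(F1)** For $\mathfrak g=\mathcal L(R)$, there is $d$ such that
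$$[\mathfrak g,\mathfrak g]_n=\sum_{m\in A}[\mathfrak g_m,\mathfrak g_{n-m}]$$
whenever $A$ contains more than $d$ elements of each residue class. This is polynomial interpolation in $m$.

**(F2)** If $J\subset R$ is a $\mathbb C[\partial]$-submodule of full rank, then $[J,J]=[R,R]$. Here $[J,J]$ is the $\mathbb C[\partial]$-span of the coefficients of $\lambda$-brackets. To see this, choose $f\ne0$ with $f(\partial)R\subset J$. For $a,b\in R$,
$$f(-\lambda)f(\lambda+\partial)[a_\lambda b]\equiv0\pmod{[J,J]}.$$
The factor $f(-\lambda)f(\lambda+\partial)$ has constant leading coefficient in $\lambda$, so it can be cancelled.

**Proposition 5.1.** *Let $F$ be a finitely generated graded Lie superalgebra. Let $I$ be a minimal nonzero graded ideal that is two-sided, has linear growth and has zero centralizer in $F$.*

(a) *$I^+$ is finitely generated.*

(b) *If $I=F$, then $F\cong\mathcal L(R)/\text{center}$ for a finite simple Lie conformal superalgebra $R$, graded by some $\mathbb Z/P$.*

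*Proof.* Apply Theorem C to $M=I$. We obtain a faithful representation $\rho$ of $F$ on $\widetilde M$, and identifications $I_n=\widetilde M_n$ for $n$ outside a finite set $\Sigma$.

For $m,n,m+n\notin\Sigma$, let $\beta(m,n)$ be the bracket $I_m\otimes I_n\to I_{m+n}$ in these coordinates. On fixed residue classes, it is polynomial in $n$, of degree bounded independently of $m$. By skew-symmetry, the same holds with $m$ and $n$ exchanged. Interpolation shows that $\beta$ is a polynomial in $(m,n)$.

Skew-symmetry and the Jacobi identity hold on a Zariski dense set, hence identically. So $\beta$ makes $\widetilde M$ into a twisted loop algebra $\mathfrak g=\mathcal L(\widetilde R)$. For $m\notin\Sigma$ and $x\in I_m=\mathfrak g_m$, we have $\rho(x)=\operatorname{ad}_{\mathfrak g}x$, since both are polynomial and they agree in almost all degrees.

For a graded Lie superalgebra $G$, let $G^\circ$ be the intersection over $l$ of the subalgebras generated by $\bigoplus_{|n|\ge l}G_n$. It is stable under all homogeneous derivations. The algebras $\rho(I)$ and $\operatorname{ad}\mathfrak g$ agree outside $\Sigma$, so (F1) gives
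$$\rho(I^\circ)=(\operatorname{ad}\mathfrak g)^\circ=\operatorname{ad}[\mathfrak g,\mathfrak g].$$

The map $\operatorname{ad}$ is injective on $\mathfrak g_m$ for $m\notin\Sigma$. Thus $\beta\ne0$, so $[\mathfrak g,\mathfrak g]$ is nonzero in some degree outside $\Sigma$, and $I^\circ\neq0$. By minimality,
$$I=I^\circ\cong\operatorname{ad}[\mathfrak g,\mathfrak g].$$
In particular, $[\mathfrak g,\mathfrak g]_m=\mathfrak g_m$ for $m\notin\Sigma$.

Put $R=[\widetilde R,\widetilde R]$. The image of $\mathcal L(R)\to\mathfrak g$ is $[\mathfrak g,\mathfrak g]$, so $R$ has full rank. By (F2), $R$ is perfect. We obtain a surjection $\mathcal L(R)\to I$ that is bijective in almost all degrees.

An element of its kernel commutes with almost all components, and hence with all of them, by polynomiality. Since $I$ is centerless, the kernel is the center. By (F1), $I_n\subset[I^+,I^+]$ for large $n$. This proves (a).

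Suppose $I=F$. A nonzero $\mathbb Z/P$-graded ideal $J$ of $R$ gives a nonzero graded ideal of $F$, which must be $F$. So $J$ has full rank, and $J=R$ by (F2).

Let $g$ act on $R_j$ by $\zeta^j$, where $\zeta=e^{2\pi i/P}$. The $g$-conjugates of a maximal ideal of $R$ have zero intersection. Since $R$ is perfect, the Chinese remainder theorem shows that it is a direct sum of $l$ simple ideals, permuted cyclically by $g$.

Projection to one summand identifies the $\zeta^n$-eigenspace of $g$ with the $\zeta^{ln}$-eigenspace of $g^l$ in that summand. We may therefore replace $R$ by this summand, graded by $\mathbb Z/(P/l)$. This proves (b). ∎

## 6. Theorem A for one-sided or finitely generated algebras

Let $L$ be graded-simple of linear growth.

### 6.1. The one-sided case

Suppose $L$ is not two-sided. Reversing the grading if necessary, assume $L_n=0$ for $n\ll0$. Then $S=\prod L_n$ is a linearly compact Lie superalgebra. The lowest terms of the elements of a nonzero closed ideal span a nonzero graded ideal of $L$. So $S$ is simple.

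If $S$ is finite-dimensional, $L$ has type 1. Otherwise (Q2) applies. By (Q3), the grading derivation is conjugate to a diagonal linear field. Its coefficient of $t\partial_t$ is nonzero, because it has infinitely many eigenvalues. Its eigenvectors then span exactly the polynomial fields in $S$. Thus $L$ has type 3.

### 6.2. The two-sided, finitely generated case

By Proposition 5.1, $L\cong\mathcal L(R)/\text{center}$ with $R$ simple. Let $g$ be the automorphism defining the $\mathbb Z/P$-grading of $R$.

For any space $Y$ with commuting operators $T$ and $g$, put
$$Y(T,g)=\bigoplus_{s\in\mathbb C}\{y\in Y:Ty=Ps\,y,\ \ gy=e^{2\pi is}y\}.$$
The map $a_n\mapsto a\otimes e^{nt}$ identifies $\mathcal L(R)$ with $\mathcal A(R)(T,g)$, graded by $T$. This subalgebra is dense in $\mathcal A(R)$.

Suppose first that $R=\operatorname{Cur}\mathfrak s$. Then $g$ preserves the unique maximal closed ideal $t\mathfrak s[[t]]$ of $\mathfrak s[[t]]$. As $g$ commutes with $\partial_t$, it acts on every Taylor coefficient by the same automorphism of $\mathfrak s$. So $L$ has type 2.

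Otherwise let $S$ be as in (Q4). By density, $L$ is the image of $\mathcal L(R)$ in $S$. In the two volume-preserving cases, let $\widehat S$ be the algebra of all fields preserving the volume form. In the other cases, put $\widehat S=S$. Then
$$L=\widehat S(T,g)'.\tag{4}$$
The inclusion $\subset$ holds because $L$ is perfect. If $\mathcal A(R)=S$, the reverse inclusion follows from $L=S\cap\widehat S(T,g)$. For $K_4'$, it follows because the bracket of lifts of two simultaneous eigenvectors is a simultaneous eigenvector in $\mathcal A(R)$.

**Linearizing $g$.** In the volume-preserving cases, a substitution $\xi_i\mapsto e^{bt}\xi_i$ or $t\mapsto t(1+\xi_1\cdots\xi_N)$ makes the volume form standard. These substitutions commute with $GL_N$ and $SL_N$ respectively. They turn $T$ into $\partial_t+v$, where $v$ is a multiple of $\sum\xi_i\partial_{\xi_i}$ or equals $\xi_1\cdots\xi_N\partial_t$. In the other cases put $v=0$.

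Let $\bar g\in H$ be the component of $g$ given by (Q3). The lowest term of the equation $gTg^{-1}=T$ shows that $\bar g\in H_0$.

Also, $g$ fixes the class of $T$ in $\operatorname{Der}S/S$. This is the class of the homogeneous element $v$, so $\bar g$ fixes it as well. Now $v$ lies in an $H$-stable subspace meeting $S$ trivially, namely $\mathbb Cv$, or the outer $\mathfrak{sl}_2$ for $S(1,2)'$. Hence $\bar g$ fixes $v$ and commutes with $T$.

Thus $g$ and $\bar g$ have finite order and differ by an element of the centralizer of $T$ in $\operatorname{Aut}_1S$. This centralizer is prounipotent. The first cohomology of a finite group with coefficients in a complex prounipotent group is trivial. So, after a conjugation fixing $T$, we may assume $g=\bar g$.

For $S(1,2)'$, we can further assume that $g$ is a linear substitution:

- If $v=0$, conjugate $g$ into the standard torus of $SO_4$.
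- If $v\neq0$ is semisimple, its centralizer in $SO_4$ is $GL_2$.
- If $v\neq0$ is nilpotent, the finite-order elements of its centralizer lie in the first $SL_2$.

Return to the coordinates of (Q4). In every case $g$ is now a linear substitution of the $\xi_i$, and $\det g=1$ for $\widetilde S_N$.

Choose linear coordinates with $g\xi_j=e^{2\pi is_j}\xi_j$, and put
$$z=e^{Pt},\qquad\eta_j=e^{Ps_jt}\xi_j.\tag{5}$$
The operation $Y\mapsto Y(T,g)$ takes the formal functions to $\mathcal O_N$ and the formal vector fields to $W(N)$. The grading by $T$ is diagonal.

**The cases $W$, $S$ and $\widetilde S$.** For $W_N$, (4) gives $W(N)$. Under (5), $e^{at}\mathrm{vol}(t,\xi)$ becomes a constant multiple of $z^\gamma\mathrm{vol}(\log z,\eta)$ for some $\gamma$. So $S_{N,a}$ gives $S(N;\gamma)$.

For $\widetilde S_N$ we can choose $\sum s_j=0$. Then $\xi_1\cdots\xi_N=\eta_1\cdots\eta_N$ and the Berezinian is constant. So we obtain $\widetilde S(N)$.

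**The contact cases.** We use spectral flow, as in [SS]. In a suitable orthonormal basis, write $g=g_1e^{2\pi ih}$. Here $g_1$ is $-1$ or $\operatorname{diag}(1,-1,\dots,-1)$, and $h\in\mathfrak{so}_N\subset S$ is semisimple and commutes with $g_1$. For $E(1,6)$ we have $g\in SO_6$, so $g_1=-1$. By definition,
$$S(T,g)=S(T-P\operatorname{ad}h,\ g_1).$$

The operator $T$ is surjective and commutes with the semisimple operators $g_1$ and $\operatorname{ad}h$. So there is $y\in S$ of degree $2$ with $Ty=Ph$, $g_1y=y$ and $[h,y]=0$. The automorphism $\exp(-\operatorname{ad}y)$ carries the displayed algebra onto $S(T,g_1)$. It carries the grading operator $T$ to $T+P\operatorname{ad}h$.

Apply (5) to $g_1$, with $s_j\in\{0,\frac12\}$, and rescale the $\eta_j$. The contact form becomes proportional to one of the two forms in §1, and the grading is diagonal. We obtain $K(N;1)$ or $K(N;2)$.

For $E(1,6)$ we obtain $S(T,-1)$. This is the Neveu–Schwarz mode algebra of $CK_6$, written in the coordinate $\log z$. It is the algebra $CK(6)$.

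So $L$ has type 2 or 4.

## 7. Finite generation

To finish the proof of Theorem A, we show that a two-sided graded-simple algebra $L$ of linear growth is finitely generated. The idea is to approximate $L$ by algebras already classified, which have a uniformly bounded number of generators.

**Lemma 7.1.** *For $Q$ of type 1–4, the dimensions of $Q^\pm/[Q^\pm,Q^\pm]$ are bounded in terms of $\dim Q_0$.*

*Proof.* In types 1 and 2, $Q_0$ is the fixed algebra of a finite-order automorphism of a finite-dimensional simple superalgebra $\mathfrak s$. For type 1, reduce the grading modulo a large integer to see this.

The automorphism preserves a Levi subalgebra of the even part of $\mathfrak s$. The fixed algebra of a finite-order automorphism of a simple Lie algebra has at least half its rank. So every simple factor of the Levi subalgebra has rank at most $2\dim Q_0$. By Kac's list, this bounds $\dim\mathfrak s$.

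This settles type 1. In type 2, $Q^+$ is generated by $Q_1\oplus\dots\oplus Q_P$, because $\mathfrak s$ is perfect. This space has dimension $\dim\mathfrak s$. The same argument applies to $Q^-$.

In types 3 and 4, $Q$ is a graded subalgebra of $W(N)$. Its fields of the form $\sum a_{ij}\eta_i\partial_{\eta_j}$ form a graded subalgebra isomorphic to $\mathfrak{gl}_N$, $\mathfrak{sl}_N$, $\mathfrak{so}_N$ or $\mathfrak{so}_{N-1}$. A Cartan subalgebra of it lies in $Q_0$, so $N\le2\dim Q_0+2$.

Put $r=(N+1)2^N$ and $m=|\deg z|$. Any $m$ consecutive components of $W(N)$ have total dimension $r$.

The algebra $Q$ contains homogeneous even fields that reduce to $\partial_z$ and $z^2\partial_z$ modulo the $\eta_i$. Let $x$ be the one of degree $m$. The equation $[x,X]=0$ is a first-order linear differential system in $z$ for the $r$ coefficients of $X$, with invertible leading coefficient. So $\dim\ker\operatorname{ad}x\le r$.

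Counting dimensions in degrees $1,\dots,n$, for all $n$, now gives $\dim Q^+/[x,Q^+]\le2r$. The other field gives the same bound for $Q^-$. ∎

**Lemma 7.2.** *Some even element of $L_0$ has a nonzero eigenvalue on $L$.*

*Proof.* Suppose not. By Engel's theorem, $L_0$ acts nilpotently on every $L_n$.

Take $x\neq0$, homogeneous for degree and parity. Since $L$ is graded-simple, there is a finitely generated graded subalgebra $F\ni x$ such that $x\in[I,I]$, where $I$ is the ideal of $F$ generated by $x$. Then $I=[I,I]$.

Factor $F$ by a graded ideal maximal among those not containing $x$. Now $I$ is the unique minimal nonzero graded ideal of $F$. It is perfect, so its centralizer is zero.

If $I$ had a lowest or highest degree $b$, then $I=U(F)I_b$. The equality $I=[F,I]$ and PBW would give $I_b=[F_0,I_b]$, contradicting nilpotency. So $I$ is two-sided. By Proposition 5.1(a), $I^+$ is finitely generated.

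We finish with an argument on generators of top degree, in the manner of Mathieu's work on graded Lie algebras. Let $d$ be the largest degree in which $I^+/[I^+,I^+]$ is nonzero. Put
$$A=[I^+,I^+]_d+[I_0,I_d].$$
By nilpotency, $A\ne I_d$.

We show by induction on $m>0$ that $[I_{d+m},I_{-m}]\subset A$. The space $I_{d+m}$ is spanned by brackets $[I_a,I_b]$ with $a,b>0$. By the Jacobi identity, it suffices to consider $[I_{a-m},I_b]$ with $a,b>0$ and $a+b=d+m$. If $a\ge m$, this lies in $A$ by definition. If $a<m$, it lies in $A$ by induction.

Thus $[I,I]_d=A\neq I_d$, a contradiction. ∎

*End of the proof of Theorem A.* Take $h\in L_0$ as in Lemma 7.2. Let $Y$ be the sum of the generalized eigenspaces of $\operatorname{ad}h$ with nonzero eigenvalue. Then $Y+[Y,Y]$ is a nonzero graded ideal, so it equals $L$.

Let $F^{(l)}$ be the subalgebra generated by the $Y_n$ with $|n|\le l$. These subalgebras exhaust $L$, so $h\in F^{(l)}$ for large $l$. Since $[h,Y_n]=Y_n$, the algebra $F^{(l)}$ is then perfect and is generated by $h$ as an ideal.

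Choose a graded ideal $J^{(l)}$ of $F^{(l)}$ maximal among those not containing $h$. The quotient $Q^{(l)}=F^{(l)}/J^{(l)}$ is finitely generated, graded-simple and of linear growth. By §6, it has one of the types 1–4.

Fix $n$ with $L_n\neq0$. By Burnside's theorem, finitely many elements of $U(L)_0$, together with the parity operator, generate $\operatorname{End}L_n$. Also $h\in U(L)L_n$. For large $l$, all the elements involved lie in $U(F^{(l)})$, and $L_n\subset F^{(l)}$. An ideal of $F^{(l)}$ that meets $L_n$ nontrivially then contains $h$. Hence $J^{(l)}\cap L_n=0$.

So on any fixed finite range of degrees, $Q^{(l)}$ agrees with $L$, brackets included, once $l$ is large. In particular, $\dim Q^{(l)}_0=\dim L_0$. The bound in Lemma 7.1 is therefore independent of $l$, and it also bounds $\dim L^\pm/[L^\pm,L^\pm]$.

Thus $L$ is finitely generated, and §6.2 applies. ∎

## 8. Proof of Theorem B

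Put $\omega=\eta_1\cdots\eta_N$ and $L=\widetilde S(N)$, graded by $D$. Its dimensions are bounded because $L\subset W(N)$.

**A Virasoro subalgebra.** Put
$$\ell_n=z^n\big((1-\omega)D+n\,\eta_1\partial_{\eta_1}\big).$$
Direct computation gives $\operatorname{div}((1+\omega)\ell_n)=0$ and $[\ell_m,\ell_n]=(n-m)\ell_{m+n}$. Since $\mathrm{Vir}$ is perfect, these fields lie in $L$.

**Simplicity.** The operator $\operatorname{ad}(\omega D)$ is nilpotent and commutes with $\operatorname{ad}D$. So the $L_n$ are the generalized eigenspaces of $\operatorname{ad}\ell_0$, and every ideal is graded.

By the identification in §6.2 with $P=1$, we have $L=\mathcal L(R)$ for $R=\widetilde S_N$. It is centerless, being dense in $\mathcal A(R)$.

Let $J$ be an ideal of $L$ containing some $a_m\neq0$. By interpolation,
$$\{c\in R:c_n\in J\text{ for all }n\}$$
is an ideal of $R$. It contains $[a_\lambda b]|_{\lambda=m}$ for every $b\in R$. One of these elements is nonzero, because $a_m$ is not central. So this ideal is $R$, and $J=L$.

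**Non-isomorphism.** Every other algebra of type 4 contains an even ad-diagonalizable element with finite-dimensional eigenspaces, namely its usual degree-zero Virasoro generator. We show that $L$ contains no such element.

For $f\in\mathcal O_N$, let $\int f$ be the coefficient of $z^0\omega$ in $(1+\omega)f$. Then $\int1=1$. A divergence has no $z^0\omega$ term, so $\int X(f)=0$ whenever $\operatorname{div}((1+\omega)X)=0$. For any two homogeneous fields,
$$[X,Y](z)/z=X\big(Y(z)/z\big)-(-1)^{|X||Y|}\,Y\big(X(z)/z\big).$$
Since $L$ is spanned by brackets of volume-preserving fields, it follows that
$$\int X(z)/z=0\qquad(X\in L).\tag{6}$$

Suppose $X\in L$ is even and ad-diagonalizable, with finite-dimensional eigenspaces. Let $\mathfrak n$ be the ideal of $\mathcal O_N$ generated by the $\eta_i$. Reduction modulo $\mathfrak n$ maps the even part of $L$ onto $\mathrm{Vir}$. The image of $X$ is ad-diagonalizable, so it equals $\alpha D$ for some $\alpha\in\mathbb C$.

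The odd part of $L$ maps onto the odd part of $W(N)/\mathfrak nW(N)$, which is
$$\mathcal N=\bigoplus_i\mathbb C[z^{\pm1}]\,\partial_{\eta_i}.$$
Indeed, the fields $f(z)(1-\omega)\partial_{\eta_i}$ preserve the volume form, and bracketing with $\mathfrak{sl}_N$ shows that they lie in $L$.

If $\alpha=0$, then $X$ acts $\mathbb C[z^{\pm1}]$-linearly on $\mathcal N$, so its eigenspaces are infinite-dimensional. Hence $\alpha\neq0$, and we may assume $\alpha=1$.

The eigenvalues of $X$ make $\mathcal N$ a graded module over the graded field $\mathbb C[z^{\pm1}]$. So $\mathcal N$ has a basis of eigenvectors. Lift them to odd eigenvectors $Y_1,\dots,Y_N\in L$. Since $\mathfrak n$ is nilpotent, $X,Y_1,\dots,Y_N$ is an $\mathcal O_N$-basis of $W(N)$.

Lift $zD$ to an even $Y\in L$ with $[X,Y]=Y$, and write $Y=wX+\sum w_iY_i$. Comparing coefficients of $X$ gives $X(w)=w$. Also $w\equiv z\pmod{\mathfrak n}$, so $w=ze^f$ with $f$ even and nilpotent. Therefore
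$$1=X(w)/w=X(z)/z+X(f).$$
Integrating and using (6) gives $1=0$, a contradiction. ∎
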